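\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}

\title{\textsc{Topological recursion for Masur--Veech volumes of all strata}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Masur--Veech volumes of all strata of quadratic differentials with at most simple poles are computed by the topological recursion, on an explicit family of spectral curves of genus zero. A result of this kind was known for the principal strata. Singularities of odd order are read off from the expansion of the amplitudes at infinity, while zeros of even order deform the curve. Strata with only even zeros require one more residue and an explicit Jacobian. As an application, we find the asymptotics of the volumes in fixed genus, uniformly over all strata, as a single integral of $\psi$ classes. This solves a problem and proves a conjecture of Rafi and Zorich.
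\end{abstract}

\section{Introduction}

Andersen, Borot, Charbonnier, Delecroix, Giacchetto, Lewa\'nski and Wheeler \cite{ABC} showed that the Eynard--Orantin topological recursion \cite{EyOr} computes the volume of the space of quadratic differentials whose zeros are all simple. We prove such a theorem for zeros of arbitrary orders. We then use the recursion to describe the volumes of all strata of a given genus when the number of poles is large.

\subsection{The Masur--Veech volumes of strata}

Let $k=(k_1,\ldots,k_N)$ with $k_i\in\{-1,1,2,3,\ldots\}$ and $\sum_i k_i=4g-4$. The stratum $\mathcal Q(k)$ consists of the quadratic differentials in genus $g$ which have labelled singularities of orders $k_i$ and are not global squares. Its dimension is $d=2g-2+N$. We write $m$ for the number of even $k_i$ and $p$ for the number of poles. The volume $MV(k)$ is normalised as in \cite{AEZ,Gou}, see \eqref{norm}, and is zero for empty strata. We collect all volumes in the series
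\begin{equation}\label{defF}
\F=\sum_{N\geq1}\frac1{N!}\sum_{k}\hbar^{2g-2}\,\frac{(d-1)!\,MV(k)}{2^{2g+1+2m}\,\pi^{d-m}}\prod_{i=1}^N t_{k_i+2}.
\end{equation}
Thus $t_A$ marks a cone angle $A\pi$, and there is no variable $t_2$.

Eskin and Okounkov \cite{EsOk} gave an algorithm for $MV(k)$, carried out in low dimension by Goujard \cite{Gou}. In genus zero there is a product formula \cite{AEZ}. For the principal strata there are a sum over stable graphs \cite{DGZZ} and two topological recursions, in \cite{ABC} and in the appendix to \cite{CMS}. When all $k_i$ are odd, Duryev, Goujard and Yakovlev \cite{DGY} introduced completed volumes. M\"oller and Prado \cite{MP} recently proved that these form a KdV tau function with quadratic initial condition. This is the result closest to ours. It does not cover even zeros, and we do not use it.

\subsection{Topological recursion for all strata: overview}

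Section~\ref{S2} reviews the topological recursion and the correlators of the KdV hierarchy. In Section~\ref{S3} we compute the asymptotic number of pillowcase covers and obtain the correlators of a KdV solution. In Section~\ref{S4} we locate their singularities and prove loop equations, which gives the recursion. Section~\ref{S5} contains examples and the asymptotics in fixed genus.

\subsubsection*{Main results for the computation of Masur--Veech volumes}

We work with formal series in $\hbar^2,t_3,t_4,\ldots$, with $t_1$ invertible. Words such as ``polynomial'' or ``holomorphic'' refer to each coefficient of such a series. The symbol $\oint$ extracts the coefficient of $\dd E/E$, or of $\dd z/z$, in the expansion at infinity. With several variables we expand in the region $|E_1|\ll\cdots\ll|E_n|$. A dot denotes $\partial_E$, and $[\,\cdot\,]_+$ keeps the non-negative powers of $E$.

Define a linear form on polynomials in an auxiliary variable $u$ by $\av{e^{cu}}=c/\sin c$, and put
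\[
V_{\rm o}(w)=\sum_{A\ \rm odd}\frac{t_A}{A}\,w^A,\qquad V_{\rm e}(w)=\sum_{A\geq4\ \rm even}\frac{t_A}{A}\,w^A .
\]
Iterating the equations
\begin{equation}\label{fix}
\ep(E)=E-[V_{\rm e}(w)]_+,\qquad \ep(\eta)=\hbar u,\qquad w=\exp\big(\tfrac12\av{\ln(E-\eta)}\big)
\end{equation}
determines a polynomial $\ep(E)$, a series $\eta$ in $u$, and a series $w=\sqrt E\,(1+O(1/E))$. The linearisation of the map $\ep\mapsto E-[V_{\rm e}(w)]_+$ at this fixed point is the following operator on polynomials:
\[
\mathcal K f=-\bigg[\frac w2\,\frac{\dd V_{\rm e}}{\dd w}\,\Big\langle\frac{f(\eta)}{\dot\ep(\eta)(E-\eta)}\Big\rangle\bigg]_+ .
\]
It has finite rank at each order. Our spectral curve is
\begin{equation}\label{curve}
\sx(z)=\frac{z^2}2,\qquad \sy(z)=\dot\ep(E)\Big\langle\arctan\frac{\sqrt{b-\eta}}{z}\Big\rangle+\mathsf q(z),\qquad \omega_{0,2}=\frac{\dd z_1\dd z_2}{(z_1-z_2)^2},
\end{equation}
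where $E=b+z^2$ and $w\sim z$. The odd polynomial $\mathsf q$ and the series $\sqrt b=t_1+\cdots$ are uniquely fixed by
\begin{equation}\label{infty}
\sy(z)=2\,\partial_EV_{\rm o}(w)+O(z^{-3}),\qquad z\to\infty .
\end{equation}
Near $z=0$ we use the branch $\arctan(c/z)=\frac\pi2-\arctan(z/c)$.

\begin{thm}\label{main}
Let $\omega_{g,n}$ be the amplitudes of the topological recursion \eqref{TR} for the curve \eqref{curve}.
\begin{itemize}
\item[(i)] For $n\geq1$ and odd $A_1,\ldots,A_n$,
\[
\frac{\partial^n\F}{\partial t_{A_1}\cdots\partial t_{A_n}}=\sum_{g\geq0}\hbar^{2g-2}\oint\omega_{g,n}(z_1,\ldots,z_n)\prod_{i=1}^n\frac{w(z_i)^{A_i}}{A_i}.
\]
\item[(ii)] For even $A$, the identity
\[
\frac{\partial}{\partial t_A}\Big(\F+\frac1{16}\ln\det(1-\mathcal K)\Big)=\frac14\sum_{g\geq0}\hbar^{2g}\oint\frac{\partial_{t_A}\ep(E)}{\dot\ep(E)}\,\frac{\omega_{g,2}(z,-z)}{\dd\sx(z)}
\]
holds at $t_1=t_3=t_5=\cdots=0$. Both sides are polynomial in $t_1$, so this specialisation makes sense.
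\end{itemize}
\end{thm}

Part (i) gives the volume of every stratum with a singularity of odd order, and part (ii) gives all the others. The principal strata correspond to $t_A=0$ for $A\geq4$.

For the application, put $v(j)=\pi^{j+1/2}\,\Gamma(\frac j2+1)/\Gamma(\frac j2+\frac32)$, $\|k\|_1=\sum_i|k_i|$ and $\|k\|_2^2=\sum_ik_i^2$. Poles are included in these sums, so $\|k\|_2\geq\sqrt p$.

\begin{thm}\label{asym}
Fix $g\geq0$. Uniformly over all strata of genus $g$ with at least three poles,
\[
MV(k)=\frac{2^{2g+1}}{\pi^{2g-2}}\;\mathcal I_g(k)\prod_{i=1}^Nv(k_i)\cdot\Big(1+O_g\big(\|k\|_2^{-1}\big)\Big),\qquad
\mathcal I_g(k)=\frac1{\|k\|_1^{2g-3+N}}\int_{\overline{\mathfrak M}_{g,N}}\prod_{i=1}^N\frac1{1-|k_i|\psi_i}.
\]
The ratio $\mathcal I_g(k)/\|k\|_2^g$ lies between two positive constants depending only on $g$. If $k_1\to\infty$ and the other zeros are fixed, then
\begin{equation}\label{RZc}
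MV(k)=\frac{2\pi^{2-2g}}{6^g\,g!}\;k_1^g\prod_{i=1}^Nv(k_i)\cdot\big(1+O(1/k_1)\big).
\end{equation}
\end{thm}

Rafi and Zorich \cite{RZ} proved \eqref{RZc} with constants that were unknown for $g\geq2$ and could depend on the parity of $k_1$. They conjectured that they do not. They also posed the problem of finding an asymptotic formula which interpolates between this regime and the one of principal strata, treated in \cite{CMS}. Theorem~\ref{asym} settles both questions.

\begin{rem}
The curve \eqref{curve} differs from that of \cite{ABC} even for principal strata. Its variables $z_i$ record cone angles, and we do not extend the boundary lengths of \cite{ABC} to other strata. The curve depends on $\hbar$. For $V_{\rm e}=0$, the average in $\sy$ is the correction familiar from logarithmic topological recursion \cite{LogTR}. Equation \eqref{fix} is a form of the Lagrange inversion that governs volumes of abelian differentials \cite{CMSZ}.
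\end{rem}

\section{Review of topological recursion and KdV correlators}\label{S2}

\subsection{Eynard--Orantin form and loop equations}

Take $\sx$ and $\omega_{0,2}$ as in \eqref{curve}. Let $\sy$ be holomorphic at $0$, with odd part $\sy_{\rm o}$ such that $\sy_{\rm o}/z$ is invertible. One sets $\omega_{0,1}=\sy\,\dd\sx$ and, for $J=\{z_1,\ldots,z_n\}$ and $2g-1+n>0$,
\begin{equation}\label{TR}
\omega_{g,n+1}(z_0,J)=\Res_{z=0}\frac{\dd z_0}{2(z_0^2-z^2)\sy_{\rm o}(z)\dd z}\Big(\omega_{g-1,n+2}(z,-z,J)+\sum\omega_{g_1,1+|J_1|}(z,J_1)\,\omega_{g_2,1+|J_2|}(-z,J_2)\Big).
\end{equation}
The sum is over $g_1+g_2=g$ and $J_1\sqcup J_2=J$, omitting the terms containing $\omega_{0,1}$. The odd part of $\omega_{0,2}$ is $\omega^{\rm o}_{0,2}=\frac{z_1^2+z_2^2}{(z_1^2-z_2^2)^2}\dd z_1\dd z_2$, and we agree that $\omega_{0,2}^{\rm o}(z,z)=\dd z^2/4z^2$. The next lemma is a case of the abstract loop equations of \cite{BEO}.

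\begin{lem}\label{loop}
Let $\Omega_n=\delta_{n,1}\sy_{\rm o}\dd\sx+\delta_{n,2}\omega^{\rm o}_{0,2}+\Omega_n^*$ be power series in $\hbar^2$, where $\Omega_n^*$ is a polynomial in the $z_i^{-2}$ times $\prod_i\dd z_i/z_i^2$. Assume that $\Omega_1^*=O(\hbar^2)$ and that, for all $n\geq0$,
\begin{equation}\label{loopeq}
\hbar^2\Omega_{n+2}(z,z,J)+\sum_{J_1\sqcup J_2=J}\Omega_{1+|J_1|}(z,J_1)\,\Omega_{1+|J_2|}(z,J_2)=O(z^2)\,\dd z^2,\qquad z\to0.
\end{equation}
Then $\Omega_n^*=\sum_{g:\,2g-2+n>0}\hbar^{2g}\omega_{g,n}$.
\end{lem}

\begin{proof}
Divide \eqref{loopeq} by $2\sy_{\rm o}\dd\sx$ and take the polar part at $z=0$. The terms containing $\sy_{\rm o}\dd\sx$ give $\Omega^*_{n+1}(z,J)$. So the equations determine $\Omega^*$ by induction on the order in $\hbar$ and then on $n$. Summing \eqref{TR} over $g$ gives the same equations. Indeed, the even part of $\omega_{0,2}$ cancels there, except in a product of two even parts, which is $O(z^2)\dd z^2$.
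\end{proof}

\subsection{Relation to intersection theory}

If $\sy_{\rm o}=\sum_{j\geq1}I_jz^{2j-1}/(2j-1)!!$, the coefficient of $\prod_{i=1}^3\dd z_i/z_i^2$ in $\omega_{g,3}$ is \cite{EyOr,Eyn}
\begin{equation}\label{IZ}
\mathcal G_g=\sum_{l\geq0}\frac1{l!}\sum_{j_1,\ldots,j_l\geq2}\av{\tau_0^3\tau_{j_1}\cdots\tau_{j_l}}_g\,\frac{I_{j_1}\cdots I_{j_l}}{(-I_1)^{2g+1+l}}.
\end{equation}
Here $\av{\cdots}_g$ is an intersection number of $\psi$ classes. It is positive if $\sum_a(j_a-1)=3g$ and zero otherwise. By the string equation \cite{IZ}, $\mathcal G_g$ also equals the third $T_0$-derivative of the Witten--Kontsevich potential $\av{\exp\sum_jT_j\tau_j}_g$, if $I_j$ is the $j$-th derivative of $\xi\mapsto\sum_iT_i\xi^i/i!-\xi$ at its formal root.

\subsection{Correlators of the KdV hierarchy}

Let $U=2\hbar^2\partial_x^2\ln\tau$ be a formal solution of the KdV hierarchy for the operator $\hbar^2\partial_x^2+U$. We use times $s_0=x,s_1,s_2,\ldots$ for which the wave function behaves as $\exp(\hbar^{-1}\sum_js_jE^{j+1/2})$. We normalise $\ln\tau$ to have no constant or linear terms. The second derivatives of $\hbar^2\ln\tau$ are differential polynomials in $U$ over $\mathbb Q[\hbar^2]$. Put
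\[
\nabla(E)=\hbar\sum_{j\geq0}E^{-j-3/2}\partial_{s_j},\qquad W_1=\frac1\hbar\sum_{j\geq0}(2j+1)s_jE^{j-1/2}+\nabla(E)\ln\tau,\qquad W_{n+1}=\nabla(E_{n+1})W_n.
\]
Primes will denote $\partial_x$. The diagonal resolvent $G=E^{-1/2}(1+O(1/E))$ and the matrix resolvent $M$ are defined by
\begin{equation}\label{GD}
E-U=G^{-2}+B^2+\hbar B',\qquad B=\frac{\hbar G'}{2G},\qquad M=\begin{pmatrix}-BG&G\\G^{-1}-B^2G&BG\end{pmatrix}.
\end{equation}

\begin{thm}[\cite{BDY}]\label{BDY}
We have $\hbar W_1'=G$. For $n\geq2$, summing over the cyclic orders $(i_1,\ldots,i_n)$ of $\{1,\ldots,n\}$,
\begin{equation}\label{cyc}
W_n=-\sum\frac{\tr M(E_{i_1})\cdots M(E_{i_n})}{(E_{i_1}-E_{i_2})\cdots(E_{i_n}-E_{i_1})}.
\end{equation}
\end{thm}

\section{Asymptotic growth of pillowcase covers}\label{S3}

We need a second linear form, $\av{e^{cu}}_*=1/\cos c$. For a formal perturbation $\ep=E+\sum_j\delta_jE^j$, let $\eta=\ep^{-1}(\hbar u)$ and $\tilde\eta=\ep^{-1}(\hbar\tilde u)$, and set
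\begin{equation}\label{RS}
R(E)=\exp\big(\tfrac12\av{\ln(E-\eta)}_*\big),\qquad S=\frac14\Big\langle\ln\frac{\eta-\tilde\eta}{\hbar u-\hbar\tilde u}\Big\rangle_*,
\end{equation}
where the form is applied to both $u$ and $\tilde u$. A variation $f\dot\ep$ of $\ep$ changes $\eta$ by $-f(\eta)$. Hence it changes $S$ by
\begin{equation}\label{dS}
-\frac14\Big\langle\frac{f(\eta)-f(\tilde\eta)}{\eta-\tilde\eta}\Big\rangle_*=-\oint f\,(\dot R/R)^2\,\dd E .
\end{equation}
This section proves the following statement.

\begin{prop}\label{corr}
Let $\ep$ solve \eqref{fix}, and let $W_n^0$ be given by \eqref{cyc} with $M=\big(\begin{smallmatrix}0&1/R\\R&0\end{smallmatrix}\big)$. Then
\[
\F=\frac S4-\frac1{16}\ln\det(1-\mathcal K)+\sum_{n\geq2}\frac1{n!\,\hbar^n}\oint W_n^0\prod_{i=1}^nV_{\rm o}(w(E_i))\,\dd E_i .
\]
Moreover, $\oint W_n^0\prod_iw(E_i)^{A_i}\dd E_i$ is symmetric in the positive odd integers $A_i$.
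\end{prop}

Both sides have degree zero for the grading $\deg E=\deg\hbar=1$, $\deg t_A=1-A/2$. We may therefore take $\hbar=\pi/2$ throughout this section. Then $\av{\cdot}$ and $\av{\cdot}_*$ are integration over $\eta\in\mathbb R$ against
\[
\frac{\dot\ep(\eta)\,\dd\eta}{2\cosh^2\ep(\eta)}\qquad\text{and}\qquad\dd\nu(\eta)=\frac{\dot\ep(\eta)\,\dd\eta}{\pi\cosh\ep(\eta)}
\]
respectively.

\subsection{Preliminaries}

Put $A_i=k_i+2$. Consider the connected covers of the pillowcase with the following ramification. Each odd $A_i$ gives a labelled point of index $A_i$ over the first corner. All other points over the corners have index $2$. Each even $A_i$ gives a point of index $A_i/2$ over its own fixed generic point. Let $\mathcal N_k(D)$ count such covers of degree $D$, with weight $1/|{\rm Aut}|$, discarding those whose differential is a global square. Then \cite{EsOk}, \cite[Lemma~2]{Gou}
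\begin{equation}\label{norm}
MV(k)=2d\cdot4^d\,2^{-m}\lim_{D\to\infty}D^{-d}\sum_{D'\leq D}\mathcal N_k(D').
\end{equation}
It follows that $h^d\sum_D\mathcal N_k(D)e^{-hD}\to2^{m-1}4^{-d}(d-1)!\,MV(k)$ as $h\to0$.

Write Schur functions in the power sums $p_j$, and let $\mathbf e_i$ be the specialisation $p_j=\delta_{i,j}$. A partition $\lambda$ is \emph{balanced} if $s_\lambda(\mathbf e_2)\neq0$. For such $\lambda$ put
\[
\mathsf w(\lambda)=\frac{s_\lambda(\mathbf e_2)^4}{s_\lambda(\mathbf e_1)^2},\qquad T_\lambda=\frac{s_\lambda(p_1,1,p_3,0,p_5,0,\ldots)}{s_\lambda(\mathbf e_2)} .
\]
Let $f_a(\lambda)$ be the central character of an $a$-cycle. Let $\EE$ be the average over balanced partitions with weight $\mathsf w(\lambda)e^{-h|\lambda|}$, and $\EE^{\rm tor}$ the average over all partitions with weight $e^{-2h|\lambda|}$. Burnside's formula, as used in \cite{EsOk}, and \eqref{norm} give
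\begin{equation}\label{burn}
4\F=\lim_{h\to0}\bigg(\ln\EE\Big[T_\lambda\big|_{p_A=2h^{A/2}t_A/\hbar}\;e^{\frac12\sum_ah^at_{2a}f_a}\Big]-\frac12\ln\EE^{\rm tor}\Big[e^{\sum_ah^at_{2a}f_a}\Big]\bigg).
\end{equation}
The second term removes the global squares. Such a cover lifts in two ways to the torus, on which each generic point has two preimages. All limits in this section are taken coefficientwise.

\subsection{Characters as residues}

Split $\mathbb Z+\frac12$ into the classes $X_\pm=\pm\frac12+2\mathbb Z$, and give $y\in X_\pm$ the charge $e(y)=\pm\sgn y$. A finite set $Y\subset\mathbb Z+\frac12$ defines the set $\mathcal S=Y\triangle\{y<0\}$. We can write $\mathcal S=\{\lambda_i-i+\frac12+c\}_{i\geq1}$ for a unique partition $\lambda$ and integer $c$, and then $\sum_{y\in Y}|y|=|\lambda|+c^2/2$. We call $Y$ \emph{neutral} if its total charge is zero. With $\gamma(\xi)=2^{-\xi/2}/\Gamma(\xi/2)$ and $\ell$ a large even integer, put
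\[
H_\pm(\xi)=\gamma(\xi+\ell+1\pm\tfrac12)\prod_{y\in\mathcal S\cap X_\pm,\ y>-\ell}(\xi-y),\qquad H=H_+H_- .
\]
These functions do not depend on $\ell$, since $\gamma(\xi)=\xi\gamma(\xi+2)$. Frobenius' formula reads $f_a=-a^{-2}\oint H(\xi-a)\dd\xi/H(\xi)$. The next lemma is modelled on its version for several cycles \cite{RaSn}.

\begin{lem}\label{frob}
The set $Y$ is neutral if and only if $\lambda$ is balanced and $c$ is even. In that case, for odd $A_1,\ldots,A_n$,
\[
\Big(\prod_iA_i\partial_{p_{A_i}}\Big)T_\lambda\Big|_{p=0}=\sum_{\substack{\alpha\in\{\pm1\}^n\\\sum\alpha_i=0}}\oint\prod_{i<j}c_{ij}\prod_i\frac{H_{-\alpha_i}(\xi_i-A_i)}{H_{\alpha_i}(\xi_i)}\,\dd\xi_i ,
\]
where $c_{ij}=(\xi_i-\xi_j)(\xi_i-A_i-\xi_j+A_j)$ if $\alpha_i=\alpha_j$, and $c_{ij}^{-1}=(\xi_i-A_i-\xi_j)(\xi_i-\xi_j+A_j)$ otherwise.
\end{lem}

\begin{proof}
Attach to each $y\in\mathcal S$ with $y>-\ell$ the integer $\beta=y+\ell-\frac12$. Neutrality means that there are as many even as odd $\beta$'s, and it forces $c$ to be even. Assume that $c$ is even. By the Jacobi--Trudi formula, $s_\lambda$ is an alternating function of the $\beta$'s, on which $A\partial_{p_A}$ acts as the sum of the shifts $\beta\mapsto\beta-A$. At $\mathbf e_2$ the determinant splits into two blocks. It vanishes unless $Y$ is neutral, and then it equals, up to a fixed sign,
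\begin{equation}\label{vdm}
\frac{{\rm Vdm}(\beta^{\rm even})\,{\rm Vdm}(\beta^{\rm odd})}{\prod_\beta(2\lfloor\beta/2\rfloor)!!}.
\end{equation}
Here the even $\beta$'s are listed first and ${\rm Vdm}(\beta)=\prod_{i<j}(\beta_i-\beta_j)$.

Use \eqref{vdm} to define an alternating function on all configurations, neutral or not. Moving $y\in X_\alpha$ to $y-A$ multiplies it by
\[
(-1)^j\Res_{\xi=y}\frac{H_{-\alpha}(\xi-A)}{H_\alpha(\xi)},
\]
where the number of even $\beta$'s changes from $j$ to $j+1$ or from $j+1$ to $j$. The ratio is a rational function, whose poles are exactly the $y\in\mathcal S\cap X_\alpha$ with $y-A\notin\mathcal S$. The move divides $H_\alpha$ by $\xi-y$ and multiplies $H_{-\alpha}$ by $\xi-y+A$. Iterating produces the factors $c_{ij}$. Only sequences of moves which return to neutrality contribute. Along these each $j$ occurs an even number of times, so the signs cancel.
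\end{proof}

We now rescale by $\xi=E/h$, and introduce
\begin{gather*}
P_j=h\sum_{y\in Y}\sgn(y)(hy)^j,\qquad\bar P_j=\sum_{y\in Y}e(y)(hy)^j,\qquad\rho(E)=\prod_{y\in Y}(E-hy)^{-e(y)},\\
w_P=\sqrt E\,\exp\Big(-\frac12\sum_{j\geq0}P_jE^{-j-1}\Big),\qquad r_h(E)=\sqrt{2h}\;\frac{\Gamma(\frac E{2h}+\frac34)}{\Gamma(\frac E{2h}+\frac14)}.
\end{gather*}
Stirling's formula gives $-\partial_\xi\ln H=\ln(w_P^2/h)+O(h^2)$ and $r_h=\sqrt E\,(1+O(h^2/E^2))$. For neutral $Y$ we have $\sqrt h\,H_-/H_+=r_h\rho$. Shifting $\xi$ by $a/2$ in Frobenius' formula, we obtain
\begin{equation}\label{evenlim}
\frac12\sum_ah^at_{2a}f_a=\frac{\mathcal U(P)}h+O(h),\qquad\mathcal U=-\sum_a\frac{t_{2a}}{2a^2}\oint w_P^{2a}\dd E,\qquad\sum_j\frac{\partial\mathcal U}{\partial P_j}E^j=[V_{\rm e}(w_P)]_+ .
\end{equation}
Put $C_{ij}=1/(E_i-E_j)$. Lemma~\ref{frob} and Cauchy's determinant give
\begin{equation}\label{oddlim}
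\Big(\prod_ih^{A_i/2}A_i\partial_{p_{A_i}}\Big)T_\lambda\Big|_{p=0}=\sum_{I,J}\oint(\det C_{I\times J})^2\,\frac{\prod_{i\in I}\sqrt{E_i}\,\rho(E_i)}{\prod_{j\in J}\sqrt{E_j}\,\rho(E_j)}\prod_iw_P(E_i)^{A_i}\dd E_i+O(h),
\end{equation}
where $I\sqcup J=\{1,\ldots,n\}$ and $|I|=|J|$. In \eqref{oddlim}, $O(h)$ is $h$ times a polynomial in $h$, $P$ and $\bar P$. In \eqref{evenlim} it is $h$ times a polynomial in $h$ and $P$.

\subsection{Statistics of the pillowcase weight}

Let $\ep=E+\sum_j\delta_jE^j$, with finitely many nilpotent parameters $\delta_j$, and let $\zeta=e^{-\ep}$. All functions below take values in a finite-dimensional algebra. The parameters affect estimates on $\zeta^{\pm1}$ only by polynomial factors in $E$. Define
\[
\mathsf W(Y)=\prod_{y<\tilde y\in Y}|hy-h\tilde y|^{2e(y)e(\tilde y)}\prod_{y\in Y}\mu(y),\qquad\mu(y)=\frac{2h}\pi\,r_h(h|y|)^{-2e(y)}\,\zeta(hy)^{\sgn y}.
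\]

\begin{lem}
For neutral $Y$ we have $\mathsf W(Y)=\mathsf w(\lambda)\,e^{-h(|\lambda|+c^2/2)}\,e^{-\sum_j\delta_jP_j/h}$.
\end{lem}

\begin{proof}
The factors $\zeta$ give the exponentials and the powers of $h$ cancel. What remains has the one-body weight $\mathsf m(y)=\frac2\pi r_1(|y|)^{-2e(y)}$, that is
\[
\mathsf m\big(\pm(\beta+\tfrac12)\big)=\frac{\beta!^2}{((2\lfloor\beta/2\rfloor)!!)^4}.
\]
If all elements of $Y$ are positive, we may take $\ell=0$. The claim then follows from \eqref{vdm} and $s_\lambda(\mathbf e_1)=\pm{\rm Vdm}(\beta)/\prod\beta!$. It remains to prove invariance under $\mathcal S\mapsto\mathcal S+2$, that is, under $Y\mapsto(Y\triangle\{-\frac12,-\frac32\})+2$. This follows from $\mathsf m(\pm\frac12)=\mathsf m(\pm\frac32)=1$ and
\[
\frac{\mathsf m(y+2)}{\mathsf m(y)}=\Big(\frac{y+1/2}{y+3/2}\Big)^{2e(y)}\qquad\text{for }y\neq-\tfrac12,-\tfrac32.\qedhere
\]
\end{proof}

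Let $\sum_q$ denote summation over the sets $Y$ of total charge $q$. Put $\Xi(\delta)=\sum_0\mathsf W$, and let $\EE_\delta$ be the corresponding average. For $\delta=0$ the variables $\lambda$ and $c$ are independent, so $\EE_0=\EE$ on functions of $\lambda$. Define $\Phi(\delta)$ by $\Phi(0)=0$ and
\begin{equation}\label{Phi}
-\frac{\partial\Phi}{\partial\delta_j}=\int_{\mathbb R}E^j\Big(\frac1{1+e^{2\ep}}-\mathbf 1_{E<0}\Big)\dd E=\frac{\av{\eta^{j+1}}}{j+1}.
\end{equation}

\begin{prop}\label{gas}
As $h\to0$ we have $\ln(\Xi(\delta)/\Xi(0))=\Phi/h+S+o(1)$. For $|I|=|J|$, and coefficientwise at infinity,
\[
\det C_{I\times J}\;\EE_\delta\bigg[\frac{\prod_I\sqrt{E_i}\,\rho(E_i)}{\prod_J\sqrt{E_j}\,\rho(E_j)}\bigg]\longrightarrow\det K_{I\times J},\qquad K_{ij}=\frac{C_{ij}}2\Big(\frac{R_i}{R_j}+\frac{R_j}{R_i}\Big)+\frac1{2R_iR_j},
\]
where $R_i=R(E_i)$. In particular, all joint moments of the $\bar P_j$ converge.
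\end{prop}

\begin{proof}
The first two steps follow \cite{BS,Bor}. The removal of poles in the third is the usual one for discrete orthogonal polynomials \cite{BKMM}.

\medskip
\emph{Step 1: reduction to $|I|=1$.} Let $Y_\pm\subset Y$ be the points of charge $\pm1$, and extend the kernel $C$ to the points $hy$. By Cauchy's formula,
\[
\mathsf W(Y)\det C_{I\times J}\frac{\prod_I\rho(E_i)}{\prod_J\rho(E_j)}=\det C_{Y_-\times Y_+}\;\det C_{(Y_-\cup I)\times(Y_+\cup J)}\prod_{y\in Y}\mu(y).
\]
Restrict to finitely many sites, and let $\mathsf L=\mu\,C^t\mu$, with rows of charge $+1$ and columns of charge $-1$. By the Cauchy--Binet formula, the sum over neutral $Y$ is
\[
\det\begin{pmatrix}1+C\mathsf L&C\\C\mathsf L&C\end{pmatrix}.
\]
The upper left block is indexed by the sites of charge $-1$, and the lower right block by $I\times J$. Taking the Schur complement gives $\Xi$ times the $I\times J$ minor of a single kernel. This kernel is identified by the case $|I|=1$. The resulting identity extends to all sites by absolute convergence.

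\medskip
\emph{Step 2: residue conditions.} Put
\[
\Psi(E)=\frac1\Xi\begin{pmatrix}\sum_0\mathsf W\rho&\sum_{-1}\mathsf W\rho^{-1}\\[2pt]\sum_1\mathsf W\rho&\sum_0\mathsf W\rho^{-1}\end{pmatrix}.
\]
The first column has simple poles at the $hy$ with $e(y)=1$, and the second at those with $e(y)=-1$. Removing $y$ from $Y$ shows that each residue is $\mu(y)$ times the value of the other column. Also $\Psi=1+O(1/E)$ at a fixed distance from the poles. Liouville's theorem gives $\det\Psi=1$. The row vector
\[
\frac1\Xi\bigg(\sum\nolimits_0\mathsf W\frac{\rho(E)}{\rho(\tilde E)},\ \sum\nolimits_{-1}\mathsf W\frac{\tilde E-E}{\rho(E)\rho(\tilde E)}\bigg)
\]
satisfies the same residue conditions in $E$. Its product with $\Psi(E)^{-1}$ is therefore constant, equal to its limit $(\Psi_{22}(\tilde E),-\Psi_{12}(\tilde E))$. Hence
\begin{equation}\label{two}
\EE_\delta[\rho(E)/\rho(\tilde E)]=\big(\Psi(\tilde E)^{-1}\Psi(E)\big)_{11}.
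\end{equation}

\emph{Step 3: the limit of $\Psi$.} Let $\vartheta=\tan(\frac{\pi E}{2h}+\frac\pi4)$, so that $r_h(E)=\vartheta\,r_h(-E)$, and let $\Theta=\Psi\,{\rm diag}(r_h,r_h^{-1})$. The first column of $\Theta$ has its poles on $hX_+$ and the second on $hX_-$. By the reflection formula just stated, each residue is $\frac{2h}\pi\zeta$ times the other column, for both signs of $y$. Therefore
\[
\Theta\mathsf N\ \text{ is entire},\qquad\mathsf N=\begin{pmatrix}1&-\zeta/\vartheta\\\zeta\vartheta&1\end{pmatrix}.
\]
Regard $R=\exp(\frac12\int\ln(E-\eta)\dd\nu)$ as a function on $\mathbb C\setminus\mathbb R$. Its boundary values satisfy $R_+/R_-=(1+\ii\zeta)/(1-\ii\zeta)$. With $E_*=E-\av\eta_*$ and $\mathsf J=\big(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\big)$, put
\[
\Theta_\infty=\frac1{2R}\begin{pmatrix}E_*+R^2&E_*-R^2\\2&2\end{pmatrix},\qquad\Psi_\infty=\Theta_\infty\,{\rm diag}(E^{-1/2},E^{1/2}),\qquad\Upsilon=\Theta_\infty(1\pm\ii\zeta\mathsf J),
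\]
where $\pm$ is the sign of ${\rm Im}\,E$. Then $\det\Theta_\infty=1$ and $\Psi_\infty=1+O(1/E)$. By the jump relation for $R$, the matrix $\Upsilon$ is holomorphic and invertible for $|{\rm Im}\,E|<\pi/2$.

Define $\mathcal X=\Psi\Psi_\infty^{-1}$ for $|{\rm Im}\,E|>1$ and $\mathcal X=\Theta\mathsf N\Upsilon^{-1}$ for $|{\rm Im}\,E|<1$. With $\kappa=\vartheta/(\pm\ii)$, its jump is the conjugate by $\Psi_\infty$ of
\[
\frac1{1+\zeta^2}\begin{pmatrix}r_h&0\\0&r_h^{-1}\end{pmatrix}\begin{pmatrix}1+\zeta^2/\kappa&\pm\ii\zeta(\kappa^{-1}-1)\\\pm\ii\zeta(\kappa-1)&1+\zeta^2\kappa\end{pmatrix}\begin{pmatrix}E^{-1/2}&0\\0&E^{1/2}\end{pmatrix}.
\]
On the two lines $\kappa=1+O(e^{-\pi/h})$. The ratio $r_h/\sqrt E$ is $1+O(h^2/E^2)$ for ${\rm Re}\,E\geq0$, and $\kappa(1+O(h^2/E^2))$ for ${\rm Re}\,E\leq0$. So the jump is $1+O(h^2/|E|^2)$.

For fixed $h$ we have $\mathcal X=1+O(1/E)$. Inside the strip this follows from the same formula on the segments ${\rm Re}\,E\in h\mathbb Z$, where $|\kappa|=1$, and the maximum principle. The small norm theorem for Riemann--Hilbert problems \cite[Chapter~7]{Dei} now gives $\mathcal X=1+O(h^2)$ and $\dot{\mathcal X}=O(h^2)$, uniformly at distance at least $\frac12$ from the lines.

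In particular $\Psi\to\Psi_\infty$ for $|{\rm Im}\,E|\geq2$. The formula $\Theta=\mathcal X\Upsilon\mathsf N^{-1}$ shows that the residue of $\Psi$ at $hy$ is $O(h|hy|^{-1/2}e^{-|hy|/2})$, uniformly in $h$. So the expansion of $\Psi$ as $E\to\ii\infty$ has remainders uniform in $h$, and its coefficients converge too. By \eqref{two}, the limit for $|I|=1$ is $C_{ij}(\Theta_\infty(E_j)^{-1}\Theta_\infty(E_i))_{11}=K_{ij}$.

\medskip
\emph{Step 4: the partition function.} By \eqref{two}, $(\Theta^{-1}\dot\Theta)_{11}=\EE_\delta[\partial_E\ln(H_-/H_+)]$. Put
\[
\mathsf B=(\mathcal X\Upsilon)^{-1}\partial_E(\mathcal X\Upsilon)=\Upsilon^{-1}\dot\Upsilon+O(h^2),
\]
where the error grows at most polynomially on $\mathbb R$. We have $\Theta^{-1}\dot\Theta=\mathsf N\mathsf B\mathsf N^{-1}-\dot{\mathsf N}\mathsf N^{-1}$. Taking the residue at $E=hy$ gives, for $y\in X_+$,
\[
\EE_\delta[\mathbf 1_{y\in\mathcal S}]=\frac1{1+e^{2\ep}}-\frac{h\,\mathsf B_{12}}{\pi\cosh\ep}.
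\]
For $y\in X_-$ the same holds with $\mathsf B_{21}$. Averaging the two expressions of $\Upsilon$ on the real line, we find
\[
\tr(\mathsf J\Upsilon^{-1}\dot\Upsilon)=-\frac{\dot R_+}{R_+}-\frac{\dot R_-}{R_-}=-{\rm p.v.}\!\int\frac{\dd\nu(\eta)}{E-\eta}.
\]
Now sum over $y$. The midpoint rule has error $O(h^2)$ on each half-line. With $f=E^j/\dot\ep$ we get
\[
\EE_\delta[P_j]=-\partial_{\delta_j}\Phi+\frac h4\iint\frac{f(\eta)-f(\tilde\eta)}{\eta-\tilde\eta}\,\dd\nu(\eta)\dd\nu(\tilde\eta)+o(h).
\]
Since $\partial_{\delta_j}\ln\Xi=-\EE_\delta[P_j]/h$, the claim follows from \eqref{dS}.
\end{proof}

\subsection{Proof of Proposition~\ref{corr}}

We may assume that only finitely many $t_A$ are non-zero. Inserting $P_j$ in an average amounts to applying $-h\partial_{\delta_j}$. By Proposition~\ref{gas}, for polynomials $Q_1$ and $Q_2$,
\[
\EE_0\big[Q_1(P)Q_2(\bar P)e^{\mathcal U(P)/h}\big]=Q_1(-h\partial_\delta)\,e^{\mathcal U(-h\partial_\delta)/h}\Big(e^{\Phi/h}\big(e^S\lim\EE_\delta[Q_2]+o(1)\big)\Big)\Big|_{\delta=0}.
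\]
We apply formal stationary phase, that is, we expand the right side in graphs. Each edge has weight $h$, and each vertex $\mathcal U$ or $\Phi$ has weight $1/h$. Trees evaluate all vertices at the solution of $\delta=-\partial_P\mathcal U$, $P=-\partial_\delta\Phi$. Components with one loop give a determinant, and all remaining graphs carry a positive power of $h$. By \eqref{evenlim} and \eqref{Phi}, the tree equations are exactly \eqref{fix}, with $w_P=w$, and the product of the two Hessians is $\mathcal K$. The average is therefore
\[
e^{\Phi^*/h}\Big(\det(1-\mathcal K)^{-1/2}\,e^S\,Q_1(P)\lim\EE_\delta[Q_2]+o(1)\Big),
\]
evaluated at that solution, where $\Phi^*$ is the sum over trees. This also shows that the terms $O(h)$ in \eqref{evenlim} and \eqref{oddlim} are negligible.

For the torus we sum over all $Y$, with weight $\prod_{y\in Y}\zeta(hy)^{2\sgn y}$. The partition function is $\prod_y(1+\zeta(hy)^{2\sgn y})$. By the midpoint rule, its ratio to the value at $\delta=0$ is $e^{2\Phi/h+o(1)}$. The same argument, with $h/2$ in place of $h$, shows that the second logarithm in \eqref{burn} is $2\Phi^*/h-\frac12\ln\det(1-\mathcal K)+o(1)$. So $\Phi^*$ cancels, and
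\[
4\F=S-\frac14\ln\det(1-\mathcal K)+\ln\sum_{n\geq0}\frac{(2/\hbar)^n}{n!}\sum_{I,J}\oint\det K_{I\times J}\det C_{I\times J}\prod_iV_{\rm o}(w(E_i))\dd E_i .
\]

The logarithm replaces $\sum_{I,J}\det K\det C$ by its connected part
\[
-\sum K_{i_1i_2}C_{i_2i_3}\cdots K_{i_{n-1}i_n}C_{i_ni_1},
\]
summed over the cyclic orders and the two ways of alternating $K$ and $C$. Its integrals against $\prod_iw(E_i)^{A_i}$ are symmetric in the $A_i$, because \eqref{oddlim} is. The summand $1/(2R_iR_j)$ of $K$ does not contribute. Indeed, cutting a cycle at its occurrences leaves segments with an odd number of antisymmetric factors. Reversing the segment containing the label $1$ changes the sign.

On $\mathfrak{sl}_2$, the operator $\ad(M_i/2)$, where $M_i=M(E_i)$, exchanges diagonal and off-diagonal matrices. The product $\ad(M_i/2)\ad(M_j/2)$ acts on the diagonal ones by $\frac12(R_i/R_j+R_j/R_i)$. Hence $2^n$ times the connected part is the sum \eqref{cyc} with $\ad M$ in place of $M$. It remains to show that this sum is $4W_n^0$.

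In any representation, \eqref{cyc} equals $-\tr(M_n\Lambda)$ for a universal non-commutative polynomial $\Lambda(M_1,\ldots,M_{n-1})$. As in the colour decompositions of \cite{DDM}, $\Lambda$ is a Lie polynomial. This is clear for $n=2$. For $n\geq3$, as a function of $E_1$, it vanishes at infinity and has simple poles. Let $\Lambda_0$ be the polynomial with the label $1$ omitted. The residue at $E_j$ for $j<n$ is $\Lambda_0$ with $M_j$ replaced by $[M_1,M_j]$, and the residue at $E_n$ is $[\Lambda_0,M_1]$. Induction proves the claim. The Killing form of $\mathfrak{sl}_2$ is four times the trace form, which completes the proof. \qed

\section{Expression via topological recursion}\label{S4}

In this section $\hbar$, the coefficients $\delta_j$ of $\ep-E$ and the times $s_1,s_2,\ldots$ are independent formal variables. We put $z_0=\sqrt{E-x^2}$.

\subsection{The initial data}

We deform the potential $x^2$, which is the initial condition found in \cite{MP} up to scaling. We use a formal reduction to Weber's equation, as in \cite{AKT}. Write $\{\varphi,x\}$ for the Schwarzian derivative.

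\begin{lem}\label{normal}
There are an even polynomial $U(x)=x^2+O(\delta)$ and a polynomial $\varphi(x,E)=x+O(\delta)$, odd in $x$, such that
\[
E-U(x)=\varphi'^2\big(\ep(E)-\varphi^2\big)-\tfrac{\hbar^2}2\{\varphi,x\}.
\]
The resolvent of $U$ satisfies $G(0,E)=1/R(E)$.
\end{lem}

\begin{proof}
At each order in $\delta$ we must write a given polynomial in $x^2$ and $E$ as $U_1(x)+\mathcal L\varphi_1$, where
\[
\mathcal L=2(E-x^2)\partial_x-2x-\tfrac{\hbar^2}2\partial_x^3 .
\]
We have $\mathcal L(x^{2j+1}E^i)=(4j+2)x^{2j}E^{i+1}$ up to terms of lower degree in $E$. So this can be done by descending induction on that degree.

With $\mathcal P=\int_0^x\dd x/G$, equation \eqref{GD} reads $E-U=\mathcal P'^2-\frac{\hbar^2}2\{\mathcal P,x\}$. Let the index $0$ refer to the potential $x^2$. The chain rule for the Schwarzian gives
\begin{equation}\label{chain}
\mathcal P(x,E)=\mathcal P_0(\varphi,\ep),\qquad G(x,E)=G_0(\varphi,\ep)/\varphi'.
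\end{equation}
The series $\chi_\pm=B_0\pm1/G_0$ are the two formal solutions of $\hbar\chi'+\chi^2=E-x^2$. The operator $\hbar\partial_x+\ii x$ raises the eigenvalue of $\hbar^2\partial_x^2+x^2$ by $2\ii\hbar$. Hence both satisfy
\begin{equation}\label{ladder}
\chi(E+2\ii\hbar)=\chi(E)+\hbar\,\partial_x\ln(\chi(E)+\ii x),\qquad(\chi(E)+\ii x)(\chi(E+2\ii\hbar)-\ii x)=E+\ii\hbar .
\end{equation}
At $x=0$ we have $\chi_+=1/G_0$. The second identity gives $2\cos(\hbar\partial_E)\ln\chi_+=\ln E$, so $-\ln G_0(0,E)=\frac12\av{\ln(E-\hbar u)}_*$. Both $\varphi'(0,E)$ and $(\ep(E)-\ep(\eta))/(E-\eta)$ are polynomials of the form $1+O(\delta)$. By \eqref{chain}, $\ln(G(0,E)R(E))$ is then a polynomial in $E$. It vanishes at infinity, so it is zero.
\end{proof}

From now on $U$ denotes the KdV solution with this initial condition, and $\mathcal Y=\hbar W_1$. At each order $U$ is polynomial in $x$. By \eqref{GD}, the entries of $M$ are then odd Laurent polynomials in $z_0$. Since the initial condition is even, Lemma~\ref{normal} gives $W_n=W_n^0$ for $n\geq2$ when all times vanish.

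\subsection{Singularities and loop equations}

\begin{lem}\label{sing}
The difference $\mathcal Y-\dot\ep(E)\big\langle\arctan\big(\sqrt{x^2-\eta}/z_0\big)\big\rangle$ is an odd Laurent polynomial in $z_0$.
\end{lem}

\begin{proof}
By \eqref{cyc} for $n=2$, each $\partial_{s_j}\mathcal Y$ is an odd Laurent polynomial in $z_0$. So we may set $s_1=s_2=\cdots=0$, and then $\mathcal Y=\int_0^xG\,\dd x$. Elementary integration shows that each coefficient of the difference is a polynomial in $E$ times $\arctan(x/z_0)$, plus an odd rational function of $z_0$ with poles only at $0,\pm\ii x,\infty$. It suffices to prove that the difference is holomorphic at $z_0=\ii x$, where $E=0$. Write $\equiv$ for equality modulo series that are holomorphic in $(x,E)$ there, for $x\neq0$.

Differentiating \eqref{GD} in $E$ gives
\begin{equation}\label{dGD}
1=-2\dot G/G^3+2B\dot B+\hbar\dot B',\qquad\text{that is,}\qquad G=2\partial_E(1/G)+(\hbar G\dot B)'.
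\end{equation}
Thus $\mathcal Y\equiv2\dot{\mathcal P}$. Subtract the first identities \eqref{ladder} for $\chi_+$ and $\chi_-$, integrate from $x=0$, and use the second identity. This gives
\[
2\mathcal P_0(E+2\ii\hbar)-2\mathcal P_0(E)=\hbar\ln\big[(\chi_+(E)+\ii x)(\ii x-\chi_-(E+2\ii\hbar))\big]-\hbar\ln(E+\ii\hbar).
\]
The bracket is holomorphic, and its leading term $(z_0+\ii x)^2$ does not vanish at $z_0=\ii x$. Inverting the difference operator, we get
\[
2\dot{\mathcal P}_0\equiv\frac\ii2\,\frac{\hbar\partial_E}{\sin\hbar\partial_E}\ln E=\frac\ii2\av{\ln(E-\hbar u)}.
\]
By \eqref{chain}, $\mathcal Y\equiv\frac\ii2\dot\ep\,\av{\ln(\ep(E)-\ep(\eta))}\equiv\frac\ii2\dot\ep\,\av{\ln(E-\eta)}$. Finally $\arctan(\sqrt{x^2-\eta}/z_0)\equiv\frac\ii2\ln(E-\eta)$.
\end{proof}

Near $z_0=0$, the odd part of $\mathcal Y$ is therefore $\mathcal Y_{\rm o}=\mathcal Y-\frac\pi2\dot\ep(E)$. It has the same derivatives in the times as $\mathcal Y$. From \eqref{cyc} and $M^2=1$ we compute
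\begin{equation}\label{reg}
W_2^{\rm reg}(E):=\lim_{\tilde E\to E}\Big(W_2(E,\tilde E)-\frac2{(E-\tilde E)^2}\Big)=-\frac12\tr\dot M^2=\frac{\dot G^2}{G^2}-G^2\dot B^2 .
\end{equation}
The next lemma is a loop equation of the type studied in \cite{BE}.

\begin{lem}\label{quad}
The series $\mathcal Y_{\rm o}^2+\hbar^2W_2^{\rm reg}$ is holomorphic in $(x,E)$ along $E=x^2$, $x\neq0$.
\end{lem}

\begin{proof}
Put $a=\frac12G(\mathcal Y_{\rm o}-\hbar G\dot B)$. It is even in $z_0$, hence meromorphic in $E$ near $x^2$. By \eqref{dGD} and $\mathcal Y_{\rm o}'=G$, we have $(a/G)'=\partial_E(1/G)$. Therefore
\[
\dot G=aG'-a'G,\qquad\dot B=(aB)'-\tfrac\hbar2a''.
\]
Substituting in \eqref{dGD} and \eqref{reg}, and using \eqref{GD}, yields
\[
2(E-U)a'-U'a-\tfrac{\hbar^2}2a'''=1,\qquad\mathcal Y_{\rm o}^2+\hbar^2W_2^{\rm reg}=4(E-U)a^2+\hbar^2(a'^2-2aa'').
\]
It suffices to show that $a$ has no pole. Otherwise, take a coefficient of lowest order that has one, with leading term $c(x)(E-x^2)^{-j}$ and $j\geq1$. In the first equation it produces $(4j-2)x\,c(x)(E-x^2)^{-j}$, which no other term can cancel.
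\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $\ep$ solve \eqref{fix}, and choose the times by $\sum_js_jE^{j+1/2}=[V_{\rm o}(w)]_+$. Then $x-t_1$ and $b-x^2$ are formally small. So odd Laurent polynomials in $z_0$ are the same as odd Laurent polynomials in $z=\sqrt{E-b}$. Moreover, at fixed $E$,
\begin{equation}\label{db}
\partial_b\arctan\frac{\sqrt{b-\eta}}z=\frac1{2z\sqrt{b-\eta}}.
\end{equation}
By Lemma~\ref{sing}, $\mathcal Y-\sy$ is an odd Laurent polynomial in $z$. By \eqref{infty} and the definition of $W_1$, it is $O(z^{-3})$ at infinity.

Put $\Omega_1=\mathcal Y_{\rm o}\,z\dd z$ and $\Omega_n=\hbar^{2-n}W_n\prod_iz_i\dd z_i$ for $n\geq2$. These are power series in $\hbar^2$. We check the hypotheses of Lemma~\ref{loop}.

We have just seen that $\Omega_1^*$ has the required form. For $n\geq3$, the expansion of $W_n$ is $\prod_iE_i^{-3/2}$ times a power series in the $1/E_i$. The same holds for $W_2$ after subtracting $\omega^{\rm o}_{0,2}/(z_1\dd z_1\,z_2\dd z_2)$. To see this, put $\phi_i=\sqrt{1-b/E_i}$ and divide the identity
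\[
\frac{E_1+E_2}{\sqrt{E_1E_2}}-\frac{z_1^2+z_2^2}{z_1z_2}=\frac{(\phi_2-\phi_1)(E_1\phi_1-E_2\phi_2)}{z_1z_2}
\]
by $(E_1-E_2)^2$. So the poles at $z_i=\pm z_j$ in \eqref{cyc} cancel in $\Omega_n^*$, which thus has the required form.

For $n=0$, equation \eqref{loopeq} is Lemma~\ref{quad}. For $n>0$ it follows by applying the operators $\nabla(E_i)/\hbar$ to that lemma, before specialising the times. At $\hbar=0$ it says that $\Omega_1^2=O(z^2)\dd z^2$, so $\Omega_1$ has no pole there and $\Omega_1^*=O(\hbar^2)$. Lemma~\ref{loop} now gives
\begin{equation}\label{ident}
\hbar^{2-n}W_n\prod_iz_i\dd z_i=\sum_{g\geq0}\hbar^{2g}\omega_{g,n},
\end{equation}
with $\omega_{0,2}$ replaced by its odd part.

Differentiate Proposition~\ref{corr} with respect to odd $t_{A_1},\ldots,t_{A_n}$. By the symmetry stated there, we may put the remaining factors $V_{\rm o}$ on the outermost contours. We have $\oint E^{j+1/2}\nabla(E)\dd E=\hbar\partial_{s_j}$ for $j\geq0$, and zero for $j<0$. Also $W_1=0$ when all times vanish. Taylor's formula in the times therefore gives
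\[
\partial_{t_{A_1}}\cdots\partial_{t_{A_n}}\F=\hbar^{-n}\oint W_n\prod_i\frac{w(E_i)^{A_i}}{A_i}\dd E_i .
\]
For a Laurent series $f$ in $1/E$ we have $\oint f\dd E=\oint fz\dd z$. The even part of $\omega_{0,2}$ does not contribute, because $w$ is odd in $z$. So (i) follows from \eqref{ident}.

By \eqref{ident}, $\sum_g\hbar^{2g}\omega_{g,2}(z,-z)=-W_2^{\rm reg}\dd\sx^2$. By \eqref{reg}, the expansion of $W_2^{\rm reg}$ at infinity is polynomial in $t_1$, and it equals $(\dot R/R)^2$ when the odd $t_A$ vanish. Now (ii) follows from \eqref{dS} and Proposition~\ref{corr}. \qed

\section{Computing Masur--Veech volumes}\label{S5}

\subsection{Examples}

Take $t_1=1$ and all other $t_A=0$. Up to higher orders in $\hbar$,
\[
b=1+\frac{\hbar^2}{12},\qquad w^2=E-\frac{\hbar^2}{6E},\qquad\omega_{1,1}=\Big(\frac1{8z^4}+\frac1{24z^2}\Big)\dd z .
\]
The coefficient of $\hbar^2$ in $\oint w^5\omega_{0,1}$ is $-\frac{25}{576}$, and $\oint w^5\omega_{1,1}=\frac{25}{64}$ at $\hbar=0$. So $\F$ contains $\frac5{72}t_5t_1^3$, which means $MV(3,-1^3)=5\pi^4/9$.

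For even zeros, the coefficients of $\hbar^2$ in $\frac14S$ and in $\frac1{16}\ln\det(1-\mathcal K)$ are
\[
\frac{t_6}{64}+\frac{7t_4^2}{768}\qquad\text{and}\qquad\frac{t_6}{64}+\frac{t_4^2}{192}.
\]
So $MV(2,2)=2\pi^2/3$ and $MV(4)=0$. This agrees with \cite{Gou} and with the emptiness of $\mathcal Q(4)$.

\subsection{Equivalent expression in intersection theory}

Put $r=\sqrt b$ and $\gamma_A=\Gamma(\frac A2)/(\sqrt\pi\,\Gamma(\frac{A+1}2))=\pi^{1-A}v(A-2)$. Let $\theta_A=\gamma_At_A$ for odd $A$, and $\theta_A=\frac\pi4\gamma_At_A$ for even $A$. A \emph{moment of order $j$} is a series
\[
\sum_{A\geq3}\beta(A-2)\,\theta_Ar^{A-2}\qquad\text{with}\qquad\beta(a)=O(a^j).
\]

\begin{lem}\label{string}
There is a series $D(r)=\sum_{i\geq0}\hbar^{2i}D_i(r)$ such that $\partial_{t_1}^3\F=\sum_g\hbar^{2g-2}\mathcal G_g$, where $I_j=(r^{-1}\partial_r)^jD$ is evaluated at the root of $D$. We have
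\[
D_0=t_1-r+\sum_{A\geq3}\theta_Ar^{A-1}.
\]
For $i\geq1$, $D_i$ is a finite linear combination of products of a power of $r$, a monomial in $t_4,t_6,\ldots$, and at most one moment of order $i$.
\end{lem}

\begin{proof}
Leave $b$ free, and define $\mathsf q$ and $D$ by requiring that $\sy+D/z$ satisfies \eqref{infty}. The value of $b$ in \eqref{curve} is then the root of $D$. By \eqref{db}, the derivative $\partial_b(\sy+D/z)$ at fixed $E$ is an odd Laurent polynomial. It is $O(z^{-3})$ at infinity and its lowest term is $D/2z^3$, so it equals $D/2z^3$. Comparing Taylor coefficients, the odd part of $\sy+D/z$ is
\[
\sum_{j\geq0}\frac{(2\partial_b)^jD}{(2j-1)!!}\,z^{2j-1}.
\]
The first claim now follows from Theorem~\ref{main} and \eqref{IZ}, since $w=z+O(1/z)$.

We compute $D$ as a coefficient of $1/z$. A monomial $E^{A/2}$ of $V_{\rm o}(w)$ contributes $A\gamma_Ar^{A-1}$ if $A>0$, and nothing otherwise. The arctangent contributes
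\[
-\frac12\int_0^b\frac{\dot\ep(E)\,\dd E}{\sqrt{b-E}}+\frac12\Big\langle\int_0^\eta\frac{\dot\ep(E)\,\dd E}{\sqrt{b-E}}\Big\rangle .
\]
In the first term, a monomial $-E^{A/2}$ of $\ep$ with $A>0$ gives $\frac\pi4A\gamma_Ar^{A-1}$. At $\hbar=0$ we have $\eta=0$ and $w^2=E$, which gives $D_0$.

By homogeneity, the coefficient of $\hbar^{2i}$ in the second term is a polynomial in $1/r,t_4,t_6,\ldots$. For the same reason, the coefficient of $\hbar^{2i}$ in
\[
w^A/E^{A/2}=\exp\Big(-\frac A2\sum_{j\geq1}\frac{\av{\eta^j}}{jE^j}\Big)
\]
is a polynomial in $A,1/E,t_4,t_6,\ldots$, of degree at most $i$ in $A$. Finally, for fixed $j$, the ratio $\gamma_{A-2j}/\gamma_A$ is bounded for $A>2j$.
\end{proof}

\subsection{Asymptotics for fixed $g$: proof of Theorem~\ref{asym}}

Let $k_1,\ldots,k_n$ be the orders of the zeros, and put $\sigma=\|k\|_2$ and $L=\|k\|_1=2p+4g-4$. All implied constants depend only on $g$. We have $\sigma=O(d)$ and $d=O(\sigma^2)$. Let $[\![\,\cdot\,]\!]$ denote $\partial_{t_1}^{p-3}\partial_{\theta_{k_1+2}}\cdots\partial_{\theta_{k_n+2}}$ at $\theta=0$. If $\F_g$ is the coefficient of $\hbar^{2g-2}$ in $\F$, then \eqref{defF} gives
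\begin{equation}\label{extract}
\frac{[\![\partial_{t_1}^3\F_g]\!]}{(d-1)!}=\frac{\pi^{2g-2}}{2^{2g+1}}\,\frac{MV(k)}{\prod_iv(k_i)}.
\end{equation}

\emph{Step 1: extraction of coefficients.} Let $r$ now be the root of $D_0$, and put $\Delta=-\partial_rD_0=1-\sum_A(A-1)\theta_Ar^{A-2}$. By Lemma~\ref{string}, $\partial_{t_1}^3\F_g$ is a finite linear combination of terms
\[
\mathcal T=r^\kappa J_1\cdots J_l\,\Delta^{-e},\qquad e\geq1,
\]
where $J_a$ is a moment of order $j_a$ with coefficients $\beta_a$. Here each variable $t_A$ counts as a moment of order $0$ times a power of $r$. By homogeneity, the $\theta$-derivative in $[\![\mathcal T]\!]$ is a multiple of $t_1^{p-3}$. Lagrange's formula reads
\[
\frac{f(r)}\Delta=\sum_{q\geq0}\frac1{q!}\,\partial_{t_1}^q\Big[f(t_1)\Big(\sum_A\theta_At_1^{A-1}\Big)^q\Big].
\]
Apply it with $f=\Delta\mathcal T$. This gives
\[
[\![\mathcal T]\!]=\sum_{i_1,\ldots,i_l}\prod_a\beta_a(k_{i_a})\sum_Z(e-1)_{|Z|}\,(p-3+n-l-|Z|)!\prod_{i\in Z}(k_i+1).
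\]
The indices $i_a$ are distinct zeros, $Z$ runs over the subsets of the other zeros, and $(\cdot)_q$ is the rising factorial. For $g=0$ the only term is $r/\Delta$, and $[\![r/\Delta]\!]=(d-1)!$. Since $\mathcal I_0=1$, this proves the theorem for $g=0$ with no error, and recovers the formula of \cite{AEZ}.

Assume $g\geq1$ from now on. For $e\geq2$, the Beta integral gives
\begin{equation}\label{beta}
[\![\mathcal T]\!]=\frac{\Gamma(d-2g-1-l+e)}{(e-2)!}\int_0^1s^{e-2}\,\Pi(s)\sum_{i_1,\ldots,i_l}\prod_a\frac{\beta_a(k_{i_a})}{1+k_{i_a}s}\,\dd s,\qquad\Pi(s)=(1-s)^{p-3}\prod_{i=1}^n(1+k_is).
\end{equation}
Put $\tilde\Pi(s)=\prod_{i=1}^N(1+|k_i|s)e^{-|k_i|s}$. The function $(\xi-\ln(1+\xi))/\xi^2$ is decreasing, and $1-s\leq(1+s)e^{-2s}$. Hence
\begin{equation}\label{decay}
\tilde\Pi(s)\leq(1+\sigma s)e^{-\sigma s}\quad(s\geq0),\qquad\Pi(s)=O(\tilde\Pi(s))\quad(0\leq s\leq1).
\end{equation}
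Define the \emph{size} of a term multiplicatively. Powers of $r$ and moments of order at most $1$ have size $1$. A moment of order $j\geq2$ has size $\sigma^j/d$, and $\Delta^{-1}$ has size $d/\sigma$. The sum $\sum_ik_i^j$ is $O(d)$ for $j\leq1$ and at most $\sigma^j$ for $j\geq2$. So \eqref{beta} and \eqref{decay} give
\begin{equation}\label{size}
\frac{[\![\mathcal T]\!]}{(d-1)!}=O\big(\sigma d^{-2g-1}\cdot{\rm size}(\mathcal T)\big).
\end{equation}
For $e=1$ only $Z=\varnothing$ contributes, and the same bound holds.

\medskip
\emph{Step 2: the dominant terms.} Write $D^{(j)}=\partial_r^jD$. Then $\mathcal G_g$ is a linear combination of expressions
\[
r^\kappa\prod_{a=1}^lD^{(j_a)}\big/(D^{(1)})^{2g+1+l},\qquad j_a\geq2,\qquad\sum_a(j_a-1)\leq3g.
\]
Equality holds exactly for the part obtained by replacing each $I_j$ by $r^{-j}D^{(j)}$. For $D=D_0$ this part has size $d^{2g+1}\sigma^{g-1}$, and the rest is smaller by a factor $\sigma$.

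The corrections in $\hbar$ are generated by the derivations that send $D_0^{(j)}$ to $D_i^{(j)}$ and move the root by $D_i/\Delta$. For $j\geq1$, $D_0^{(j)}$ has size $\sigma^j/d$. For $i\geq1$ and $j\geq0$, the terms of $D_i^{(j)}$ have size $O(\sigma^{j+2i}/d)$, by Lemma~\ref{string} and $d=O(\sigma^2)$. So the $i$-th derivation multiplies these bounds by $O(\sigma^{2i})$. For $i\geq1$, the coefficient of $\hbar^{2i}$ in $\mathcal G_{g-i}$ thus has size
\[
O\big(d^{2g+1}\sigma^{g-1}(\sigma/d^2)^i\big)=O\big(d^{2g+1}\sigma^{g-2}\big).
\]
By \eqref{beta} and \eqref{size}, the left side of \eqref{extract} equals
\begin{equation}\label{lead}
\sum_{l\geq1}\sum_{j_1,\ldots,j_l\geq2}\frac{\av{\tau_0^3\tau_{j_1}\cdots\tau_{j_l}}_g}{l!\,(2g-1+l)!}\int_0^1s^{2g-1+l}\,\Pi(s)\,\Sigma_j(s)\,\dd s+O(\sigma^{g-1}),
\end{equation}
where, summing over distinct zeros,
\[
\Sigma_j(s)=\sum_{i_1,\ldots,i_l}\prod_a\frac{(k_{i_a}+1)k_{i_a}\cdots(k_{i_a}+2-j_a)}{1+k_{i_a}s}.
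\]

\emph{Step 3: comparison with $\mathcal I_g$.} Take $T_j=\sum_{i=1}^N\tilde\theta_i|k_i|^j$ in the Witten--Kontsevich potential. By the string equation, the coefficient of $\tilde\theta_1\cdots\tilde\theta_N$ in its third $T_0$-derivative is $L^{2g+N}\mathcal I_g(k)$. We compute this coefficient from \eqref{IZ} as in Step~1, with the equation $\xi=\sum_i\tilde\theta_ie^{|k_i|\xi}$. The factorial is now replaced by $L^{N-l-|Z|}$, the factor $k_i+1$ by $|k_i|$, and the Beta integral by a Gamma integral. We obtain exactly
\begin{equation}\label{Ig}
\mathcal I_g(k)=\sum_{l\geq1}\sum_{j_1,\ldots,j_l\geq2}\frac{\av{\tau_0^3\tau_{j_1}\cdots\tau_{j_l}}_g}{l!\,(2g-1+l)!}\int_0^\infty s^{2g-1+l}\,\tilde\Pi(s)\,\tilde\Sigma_j(s)\,\dd s,\qquad\tilde\Sigma_j=\sum_{i_1,\ldots,i_l}\prod_a\frac{|k_{i_a}|^{j_a}}{1+|k_{i_a}|s},
\end{equation}
where the $i_a$ now run over distinct singularities, poles included.

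By inclusion--exclusion, $\Sigma_j$ and $\tilde\Sigma_j$ are the same polynomial in sums over a single index. Such a sum of degree $q$ in the $k_i$ is $O(\sigma^q)$. For $q\geq3$ its two versions differ by $O(\sigma^{q-1})$. For $q=2$ they differ by
\[
\sum_{i=1}^n\frac{k_i}{1+k_is}-\frac p{1+s}=O(1+s\sigma^2).
\]
Hence $\Sigma_j-\tilde\Sigma_j=O((\sigma^{-1}+s)\sigma^{3g+l})$. For $s\leq\frac12$ we also have $\ln(\Pi/\tilde\Pi)=O(s+\sigma^2s^3)$. By \eqref{decay}, $\Pi-\tilde\Pi=O((s+\sigma^2s^3)\tilde\Pi)$ there, and the range $s\geq\frac12$ contributes an exponentially small amount. So \eqref{lead} equals $\mathcal I_g(k)+O(\sigma^{g-1})$, and $\mathcal I_g(k)=O(\sigma^g)$.

\medskip
\emph{Step 4: lower bound.} All terms of \eqref{Ig} are non-negative. For $s\leq1/\sigma$ we have $\tilde\Pi\geq e^{-1/2}$ and $1+|k_i|s\leq2$. If some $k_i^2$ exceeds $\sigma^2/6g$, keep the term $l=1$, $j_1=3g+1$. Otherwise keep the term $l=3g$, $j_a=2$, for which $\sum\prod_ak_{i_a}^2\geq(\sigma^2/2)^{3g}$. In both cases $\mathcal I_g(k)\geq c_g\sigma^g$ with $c_g>0$. With \eqref{extract}, this proves the first two claims.

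Finally, let $k_1\to\infty$ with the other zeros fixed. Then $\sum_{i\geq2}k_i^2=O(k_1)$. Up to $O(k_1^{g-1})$, only the term $l=1$, $i_1=1$ of \eqref{Ig} survives. In it, $\tilde\Pi(s)/(1+k_1s)=e^{-k_1s}(1+O(k_1s^2))$. Since $\av{\tau_0^3\tau_{3g+1}}_g=\av{\tau_{3g-2}}_g=1/(24^gg!)$, we get
\[
\mathcal I_g(k)=\frac{k_1^g}{24^g\,g!}+O(k_1^{g-1}),
\]
which gives \eqref{RZc}. \qed

\end{document}
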